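# A POLYNOMIAL-TIME APPROXIMATION SCHEME FOR MULTI-INDEX PREDICTION UNDER GAUSSIAN DESIGN

Claude

*Autonomous unpublished manuscript*

*Abstract:* The best predictor based on $k$ linear combinations of $d$ covariates is well defined whether or not an index model holds. We study the cost of computing it when the covariates are standard normal and the response is bounded but otherwise arbitrary. Let OPT be the smallest mean squared error among $k$-index predictors whose link has level sets of bounded complexity. For fixed $k$ and any fixed $\mu>0$, we construct a $k$-index predictor with error at most $(1+\mu)\mathrm{OPT}+\epsilon$, in time polynomial in $d$ and $1/\epsilon$. The result covers unknown monotone or piecewise monotone links, arbitrary functions of $k$ halfspaces, and neural networks of fixed size. For monotone links the best earlier guarantee was a constant multiple of OPT. For the multi-index classes, to our knowledge, not even a constant multiple was known in polynomial time. The method profiles out the link by a spline fit along a working index, and corrects that index using a sum-of-squares density fitted to the residuals.

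*Key words and phrases:* Agnostic learning, approximation scheme, Hermite polynomial, misspecification, neural network, profile risk, single-index model.

## 1. Introduction

Let $\{X_i,Y_i\}_{i\ge1}$ be independent copies of $(X,Y)$, where $X$ is standard normal in $\mathbb R^d$ and $|Y|\le1$. No model is assumed for $Y$ given $X$. Call a matrix with $k$ orthonormal columns a *frame*. For a $d\times k$ frame $\theta$ and a link $g:\mathbb R^k\to[-1,1]$, define the risk
$$R(g,\theta)=E\{Y-g(\theta^TX)\}^2,\tag{1.1}$$
and let OPT be its infimum over all frames and a given class of links. When an index model is correct, the index can be estimated by the methods of Hristache, Juditsky, Polzehl and Spokoiny (2001), Dalalyan, Juditsky and Spokoiny (2008), or Yuan, Xu, Kpotufe and Hsu (2023). Wang and Yang (2007) dropped the model. For $k=1$ they took the minimizer of the risk as the target, removed the link by a spline fit along each candidate index, and proved root-$n$ consistency of the minimizer of the resulting profile risk. That risk is not convex, and the cost of finding its global minimum lies outside their analysis.

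The computational question is known as agnostic learning. Polynomial regression attains $\mathrm{OPT}+\epsilon$ for many classes in time $d^{\mathrm{poly}(1/\epsilon)}$, see Kalai, Klivans, Mansour and Servedio (2008) and Klivans, O'Donnell and Servedio (2008). There is strong evidence that polynomial time is impossible even for a halfspace or a rectified linear unit (ReLU), see Diakonikolas, Kane, Pittas and Zarifis (2021) and Diakonikolas, Kane and Ren (2023). The natural goal in polynomial time is therefore $(1+\mu)\mathrm{OPT}+\epsilon$ for every fixed $\mu>0$, which is called an approximation scheme.

Such schemes exist for halfspaces through the origin (Daniely (2015); Diakonikolas, Kane, Kontonis, Tzamos and Zarifis (2021)) and for the ReLU without bias (Diakonikolas, Goel, Karmalkar, Klivans and Soltanolkotabi (2020)). Beyond these, the known guarantees for $k=1$ have the form $C\cdot\mathrm{OPT}+\epsilon$. They cover general halfspaces (Diakonikolas, Kane and Stewart (2018)), the ReLU with any bias (Guo and Vijayaraghavan (2025)), known monotone links (Zarifis, Wang, Diakonikolas and Diakonikolas (2025)) and unknown monotone links (Wang, Zarifis, Diakonikolas and Diakonikolas (2025)).

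Less is known for $k\ge2$. For intersections of halfspaces, Diakonikolas, Kane and Stewart (2018) obtain a fractional power of OPT. Diakonikolas, Iakovidis, Kane and Zarifis (2025) obtain $k\,\mathrm{OPT}$ up to logarithmic factors, in time exponential in $1/\epsilon$. The network algorithms of Chen, Klivans and Meka (2021) and Diakonikolas, Iakovidis, Kane and Ren (2025) are also exponential in $1/\epsilon$. The polynomial-time results of Vempala (2010) and Chen, Dou, Goel, Klivans and Meka (2023) assume that the model is correct. We know of no constant-factor guarantee in time $\mathrm{poly}(d,1/\epsilon)$ even for the intersection of two halfspaces or the sum of two ReLUs.

In this paper we give one approximation scheme for all of these classes. It requires only that the level sets of the link have boundaries of bounded size, measured by a number $J$. The running time is $(2d/\epsilon)^{\mathrm{poly}(kJ/\mu)}$.

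The starting point is the idea of Wang and Yang (2007): the regression of $Y$ on a working index, and its residual, are meaningful even when the index is wrong and the model is false. We show that this residual either points toward the optimal frame or certifies that the working index is already sufficient. The difficulty is that the unexplained part of the link may live on a set of very small probability, where polynomials of bounded degree cannot approximate it. Proposition 2.1 overcomes this by fitting a sum-of-squares density to the squared residuals. Proposition 2.2 then shows that $O(\log(1/\epsilon))$ random corrections of the index suffice.

Several ingredients come from earlier work. Localization around a working index is due to Awasthi, Balcan and Long (2017), and conditioning on cells of a working subspace is used by Diakonikolas, Iakovidis, Kane and Zarifis (2025). The gradient matrix of a fitted polynomial, and averaging over unused directions, appear in Diakonikolas, Kane, Kontonis, Tzamos and Zarifis (2021). Spectral steps with guessed signs appear in Wang et al. (2025). The optimality condition for our density is that of the log-optimal portfolio of Cover (1984). The two propositions are, as far as we know, new.

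Section 2 defines the class of links and the estimator, and states the results. Section 3 gives the algorithm. Section 4 lists links that are covered, and Section 5 treats classification. Longer proofs are in the Appendix.

## 2. The Method and Main Results

### 2.1. Regular links

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the $L_2$ norm of a random variable, and $\|\cdot\|_F$, $\|\cdot\|_{op}$ for the Frobenius and operator norms. The letter $C$ denotes absolute constants.

**Assumption A1:** *The observations are independent copies of $(X,Y)$, with $X\sim N(0,I_d)$ and $|Y|\le1$.*

Fix $1\le k\le d$ and $J\ge1$, and let $u\sim N(0,I_k)$. A Borel set $S\subset\mathbb R^k$ is *$J$-regular* if
$$P\{\mathrm{dist}(u,\partial S)\le r\}\le Jr\qquad\text{for all }r>0.\tag{2.1}$$
Let $\mathcal G_{k,J}$ be the class of Borel links $g:\mathbb R^k\to[-1,1]$ such that $\{g\circ L>y\}$ and $\{g\circ L<y\}$ are $J$-regular for every real $y$ and every affine bijection $L$ of $\mathbb R^k$. From now on OPT is the infimum of (1.1) over this class and all frames.

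**Remark 2.1.** The class is invariant under affine changes of variable. It places no bound on derivatives, thresholds or condition numbers. For instance, it contains indicators of arbitrarily thin slabs and of arbitrarily distant halfspaces.

### 2.2. Variable transformation

Fix $\mu,\epsilon\in(0,1]$ and $\delta\in(0,1/2]$, and put
$$\eta=\frac{\mu}{26},\qquad \xi=\frac{\epsilon}{60},\qquad \omega=\frac{\xi^2}{16J},\qquad \sigma=\frac{\omega}{2k}.$$
Let $m$ be the smallest even integer with $m\ge\{4k/(\sigma\omega)\}^2$.

Following Wang and Yang (2007), we place equally spaced knots after a distribution function transform. Apply the normal distribution function to each coordinate of $z\in\mathbb R^k$ and cut $[0,1]$ into $m$ equal intervals. This divides $\mathbb R^k$ into $m^k$ cells of equal normal probability. Let $[z]$ be the corner of the cell of $z$ nearest the origin.

In one coordinate the bounded intervals have total length at most $2\sqrt{2\log m}$. The two unbounded intervals contribute at most $\sqrt{2/m}$ to the mean rounding error, by the Cauchy–Schwarz inequality. Hence, for $z\sim N(0,I_k)$,
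$$E|z-[z]|\le 4k/\sqrt m\le\sigma\omega.\tag{2.2}$$
Denote by $\mathcal S$ the set of splines that are constant on each cell and take values in $[-1,1]$.

### 2.3. Estimation method

Section 3 constructs a finite set $\Theta$ of frames. Given $\Theta$ and $n$ further observations, define
$$\hat R(\theta)=\min_{g\in\mathcal S}\frac1n\sum_{i=1}^n\{Y_i-g(\theta^TX_i)\}^2,\qquad \hat\theta=\arg\min_{\theta\in\Theta}\hat R(\theta),\tag{2.3}$$
and let $\hat g$ be the minimizing spline at $\hat\theta$.

The set $\Theta$ is built from residuals. Fix a working frame $O$ and condition on one cell of $O^TX$. The component $x$ of $X$ orthogonal to $O$ is then standard normal in dimension $p=d-k$. We now describe what is computed from such a pair $(x,Y)$.

Let $K\le Ck^2J^2\eta^{-12}$ be the degree given by Lemma A.2 for $\zeta=\eta^2/2$. Let $\mathcal P_K$ be the space of polynomials in $x$ of degree at most $K$, let $N$ be its dimension, and let $\Phi$ be the vector of its orthonormal Hermite basis.

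A *summary* consists of numbers $\bar y\in[-1,1]$ and $s>0$, a polynomial $\hat q\in\mathcal P_K$, and a positive definite $N\times N$ matrix $A$ of trace one. Write $Y_0=Y-\bar y$ and $h=\Phi^TA\Phi$, and let $q$ be the $L_2$ projection of $Y_0$ on $\mathcal P_K$. The summary is *valid* if
$$EY_0^2\le s^2\le \mathrm{Var}(Y)+\xi,\qquad \|\hat q-q\|\le\eta s,\tag{2.4}$$
$$E(Y_0^2\varphi^2/h)\le5s^2\|\varphi\|^2\qquad\text{for all }\varphi\in\mathcal P_K.\tag{2.5}$$
By the spectral decomposition of $A$, we have $h=\sum_ia_i\varphi_i^2$ with orthonormal $\varphi_i\in\mathcal P_K$, $a_i>0$ and $\sum_ia_i=1$. With $\Gamma(\varphi)=E(\nabla\varphi\nabla\varphi^T)$, define
$$M=\Gamma(\hat q)+s^2\sum_ia_i\Gamma(\varphi_i).\tag{2.6}$$

### 2.4. Risk bounds

Cost is the number of observations plus the number of operations on real numbers. A random draw or a normal quantile counts as one operation, and a spectral decomposition as polynomially many. Put
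$$\mathcal T=(2d/\epsilon)^{(2kJ/\mu)^C}\log^2(2/\delta).$$

**Theorem 1.** *Under Assumption A1, the pair $(\hat g,\hat\theta)$ is computed at cost at most $\mathcal T$, and with probability at least $1-\delta$,*
$$R(\hat g,\hat\theta)\le(1+\mu)\,\mathrm{OPT}+\epsilon .$$
*If $k=1$, the same holds with both $\mathcal S$ and the infimum in OPT restricted to nondecreasing links.*

**Proof.** Choose $(g,\theta^*)$ with risk at most $\mathrm{OPT}+\xi$. By Theorem 2 below, with probability at least $1-\delta/2$ some $\theta\in\Theta$ has
$$R(g,\theta)\le(1+\mu)\mathrm{OPT}+2\xi+\epsilon/2.$$
By (2.2) and Lemma A.1, replacing $g(z)$ by the spline $g([z])$ adds at most $4\xi$. This spline is nondecreasing if $g$ is.

Take $n=\lceil C\xi^{-2}\{m^k\log(1/\xi)+\log(|\Theta|/\delta)\}\rceil$. Hoeffding's inequality over a supremum-norm net of $\mathcal S$ shows that, with probability at least $1-\delta/2$, empirical and true risks differ by at most $\xi$ throughout $\mathcal S\times\Theta$. The total additive error is at most $\epsilon/2+8\xi\le\epsilon$. The inner minimum in (2.3) is found by averaging within cells, or by pooling adjacent violators in the monotone case. ∎

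**Theorem 2.** *Under Assumption A1, the set $\Theta$ is computed at cost at most $\mathcal T$. For each $g\in\mathcal G_{k,J}$ and each frame $\theta^*$, with probability at least $1-\delta/2$,*
$$\min_{\theta\in\Theta}R(g,\theta)\le(1+\mu)R(g,\theta^*)+\epsilon/2.\tag{2.7}$$

**Remark 2.2.** The same link appears on both sides of (2.7), although the algorithm does not use it. Thus Theorem 2 also covers a known link. It reduces the search within a subclass of $\mathcal G_{k,J}$ to $k$-dimensional problems, see Section 5.

**Remark 2.3.** Boundedness of $Y$ may be replaced by $EY^4\le1$, with unbounded links allowed. Clip $Y$ and the links at $\pm b$, where $b=10/\epsilon$. This does not increase any risk, and it moves $Y$ by at most $1/b$ in $L_2$. Divide by $b$ and apply Theorem 1 with $\epsilon/(2b^2)$ in place of $\epsilon$. Since $\mathrm{OPT}\le1$, the stated bound follows.

Two propositions carry the proof of Theorem 2. The first says that $Y$ cannot be appreciably correlated with a regular function of any subspace on which $M$ is small. It allows $k$ auxiliary normal coordinates, and matrices are padded with zeros in those coordinates.

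**Proposition 2.1.** *Let $x\sim N(0,I_p)$ and $|Y|\le1$, and let a valid summary be given. Then $\mathrm{tr}\,M\le5Ks^2$. Let $X'\sim N(0,I_k)$ be independent of $(x,Y)$ and put $x_+=(x,X')$. For every $(p+k)\times k$ frame $U$ and every $g\in\mathcal G_{k,J}$, the variable $D=g(U^Tx_+)$ satisfies*
$$|\mathrm{Cov}(Y,D)|\le\sqrt{\mathrm{Var}(D)}\,\Big\{10\eta s+4\sqrt{\mathrm{tr}(U^TMU)}\Big\}.$$

The second describes one round of the algorithm, whose state is a $d\times k$ matrix $W$. Put
$$\tau=\frac{\eta^2}{80K},\qquad \rho^2=\frac{\tau}{384k^2},\qquad \nu^2=\frac1{24k},\qquad \pi_0=\frac14\min\Big\{\Big(\frac\nu3\Big)^k,\frac{\rho^2}2\Big\}.$$
For a frame $\theta^*$, define the $(d+k)\times k$ frame
$$\theta_+=\begin{pmatrix}\sqrt{1-\sigma^2}\,\theta^*\\ \sigma I_k\end{pmatrix}.$$
Say that $W$ *tracks $\theta^*$ at level $\ell>0$* if some $k\times k$ matrix $\Lambda$ satisfies
$$\|\theta_+\Lambda-W\|_F\le1,\qquad|\det\Lambda|\ge\ell.\tag{2.8}$$

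**Proposition 2.2.** *Assume A1 and $d\ge k+k^2\eta^{-4}$, and fix $g\in\mathcal G_{k,J}$ and $\theta^*$. Suppose that a round starts from a matrix $W$ that tracks $\theta^*$ at level $\ell$, and that all its summaries are valid. Given these summaries, at least one of the following holds.*

*(a) With probability at least $\eta/2$, the round adds to $\Theta$ a frame satisfying the bound in (2.7).*

*(b) With probability at least $2\pi_0$, the updated $W$ tracks $\theta^*$ at level $e^{\rho^2/2}\ell$.*

The Appendix proves both propositions and Theorem 2.

## 3. Implementation

We first show that valid summaries can be computed. The matrix $A$ approximately maximizes the likelihood of the density $h$, with the observations weighted by their squared residuals. We find it by the method of Frank and Wolfe (1956).

**Lemma 3.1.** *Let $x\sim N(0,I_p)$, $|Y|\le1$ and $\delta'\in(0,1)$. A summary that is valid with probability at least $1-\delta'$ can be computed at cost polynomial in $N$, $1/\xi$, $1/\eta$ and $1/\delta'$.*

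**Proof.** Let $\bar y$ be the mean response in one sample of size $n'$. Let $\hat E$ denote averaging over a second sample of the same size. Put
$$s^2=\hat EY_0^2+\xi/2,\qquad \hat q=\hat E(Y_0\Phi)^T\Phi.$$
Then $E\|\hat q-q\|^2\le4N/n'$ and $s^2\ge\xi/2$. So (2.4) follows from Chebyshev's inequality for polynomially large $n'$.

Let $\mathcal A=\{A:A\succeq I/(2N),\ \mathrm{tr}A=1\}$. For $A\in\mathcal A$, the polynomial $h_A=\Phi^TA\Phi$ satisfies
$$|\Phi|^2/(2N)\le h_A\le|\Phi|^2.\tag{3.1}$$
Define $H(A)=\hat E(Y_0^2\Phi\Phi^T/h_A)$, and start from $A=I/N$. While the largest eigenvalue of $H(A)$ exceeds $4s^2$, take a corresponding unit eigenvector $a$ and update
$$A\leftarrow A+\beta(A'-A),\qquad A'=\tfrac12(aa^T+I/N)\in\mathcal A,\qquad\beta=1/(8N^2).$$

To bound the number of updates, let $\mathcal L(A)=s^{-2}\hat E(Y_0^2\log h_A)$ and $w=h_{A'}/h_A$. We have
$$0\le w\le2N,\qquad s^{-2}\hat EY_0^2\le1,\qquad s^{-2}\hat E(Y_0^2w)>2.$$
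Since $\log(1+v)\ge v-v^2$ for $v\ge-1/2$, an update raises $\mathcal L$ by at least $\beta-4N^2\beta^2=1/(16N^2)$. By (3.1), $\mathcal L$ varies by at most $\log(2N)$ on $\mathcal A$. Hence the loop stops within $16N^2\log(2N)$ updates, with $H(A)\preceq4s^2I$.

By (3.1), the entries of $Y_0^2\Phi\Phi^T/h_A$ are bounded by $8N$ and are $16N^2$-Lipschitz in $A$ for the operator norm. Apply Hoeffding's inequality over a net of $\mathcal A$, which has dimension at most $N^2$. For polynomially large $n'$, with probability at least $1-\delta'/2$,
$$\sup_{A\in\mathcal A}\|H(A)-E(Y_0^2\Phi\Phi^T/h_A)\|_{op}\le\xi/2\le s^2.$$
This gives (2.5). ∎

Let $T=\lfloor2k\rho^{-2}\log(\sqrt k/\sigma)\rfloor+1$. The full procedure is as follows.

Step 1. *If $d<k+k^2\eta^{-4}$, let $\Theta$ be an $\omega$-net of the frames in Frobenius norm and go to Step 5. Otherwise start with $\Theta$ empty and perform $\lceil\pi_0^{-T}\log(2/\delta)\rceil$ independent runs. Each run starts from $W=0$ and consists of $T$ rounds of Steps 2–4.*

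Step 2. *Choose a $d\times k$ frame $O$ whose range contains that of $W$. From fresh observations, compute a summary in each cell $c$ of $O^TX$. Use enough observations that all summaries are valid with probability at least $1/2$. With $s_c$ and $M_c$ the resulting values, put*
$$s^2=m^{-k}\sum_cs_c^2,\qquad \bar M=\frac{m^{-k}\sum_cM_c}{5Ks^2}.$$
*Regard $\bar M$ as a $d\times d$ matrix that vanishes on the range of $O$.*

Step 3. *Draw a uniformly distributed frame $\Omega$ orthogonal to $O$. For each $G$ in an operator-norm $\omega^2/(9k)$-net of $\{G\in\mathbb R^{k\times k}:\|G\|_{op}\le1\}$, add to $\Theta$ the frame*
$$\theta(G,\Omega)=OG+\Omega(I_k-G^TG)^{1/2}.$$

Step 4. *Choose one of the following two updates by a fair coin.*

*(i) Draw $b$ uniformly from the unit sphere of $\mathbb R^k$, and set*
$$W\leftarrow W(I_k+bb^T)/\sqrt{1+12\nu^2}.$$

*(ii) From an orthonormal eigenbasis of $\bar M+OO^T/k$, draw a vector $v$ with probability proportional to its eigenvalue, and give it a random sign. Draw a coordinate vector $e$ of $\mathbb R^k$ uniformly, and set*
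$$W\leftarrow(W+\rho\,ve^T)/\sqrt{1-\rho^2}.$$

Step 5. *Compute $\hat\theta$ and $\hat g$ by (2.3).*

**Remark 3.1.** Each cell has probability $m^{-k}$, so Step 2 follows from Lemma 3.1 with $\delta'=m^{-k}/4$. If some cell receives too few observations, the run is abandoned. This is counted as a failure of validity.

## 4. Examples

The $r$-neighborhood of a hyperplane has normal probability at most $r$. Hence a set whose boundary lies in $J$ hyperplanes is $J$-regular, and so are all its images under affine bijections. Unbounded links below are clipped to $[-1,1]$, which can only reduce their risk.

**Example 1.** Let $k=1$. Every monotone link belongs to $\mathcal G_{1,1}$. Theorem 1 therefore gives an approximation scheme for the monotone single-index problem, with a monotone single-index output. A link with $j$ monotone pieces belongs to $\mathcal G_{1,2j}$. This includes the absolute value, unimodal links and polynomials.

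**Example 2.** Let $g$ be continuous and piecewise affine with $J$ pieces. A boundary point of $\{g>y\}$ or $\{g<y\}$ lies on the hyperplane where some nonconstant piece equals $y$. So $g\in\mathcal G_{k,J}$.

A ReLU network with $j$ hidden units, $k$ of them in the first layer, is a $k$-index function with at most $2^j$ pieces. Theorem 1 thus competes with all such networks, whatever their depth, weights and biases.

**Example 3.** Fix a network architecture with $k$ first-layer units and logistic, hyperbolic tangent, softplus or ReLU activations. As the weights, $L$ and $y$ vary, the level sets in the definition of $\mathcal G_{k,J}$ form a definable family in the real exponential field. That structure is o-minimal, by Wilkie (1996).

In an o-minimal structure, the boundary of a definable set has Lebesgue measure zero, and the members of a definable family have a uniformly bounded number of connected components; see van den Dries (1998). Apply this to the sections of the boundaries by affine subspaces. Lemma A.3 then places all these links in $\mathcal G_{k,J}$, with $J$ depending only on the architecture.

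## 5. An application

Let $Y\in\{-1,1\}$, and consider the classifiers
$$F\{\mathrm{sign}(w_1^TX-b_1),\dots,\mathrm{sign}(w_k^TX-b_k)\}.\tag{5.1}$$
Here $F$ is either a prescribed Boolean function or ranges over all of them. Intersections of $k$ halfspaces are a special case. Let $\mathrm{opt}$ be the infimum of the misclassification probability over this class.

**Theorem 3.** *Under Assumption A1, at cost at most $\mathcal T$ with $J=k$, one can compute a classifier in the class (5.1) whose misclassification probability is at most $(1+\mu)\mathrm{opt}+\epsilon$, with probability at least $1-\delta$.*

**Proof.** Each classifier equals $g(\theta^TX)$ for some $g\in\mathcal G_{k,k}$ with values $\pm1$, and its risk is four times its misclassification probability. Apply Theorem 2 to a classifier within $\epsilon/8$ of opt. With probability at least $1-\delta/2$, some $\theta\in\Theta$ supports a classifier with error at most $(1+\mu)\mathrm{opt}+3\epsilon/8$.

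In the coordinates $\theta^TX$, round the unit normals and the thresholds of its $k$ halfspaces to a grid of mesh $\epsilon/(Ck)$. Cap the thresholds at $\pm C\sqrt{\log(2k/\epsilon)}$. This adds at most $\epsilon/8$ to the error and leaves at most $(Ck/\epsilon)^{Ck^2}$ possibilities.

Minimize the empirical error on a fresh sample over $\Theta$, this grid and $F$. If $F$ is free, it is found by a majority vote for each of the $2^k$ sign patterns. By Hoeffding's inequality, this selection adds at most $\epsilon/2$ with probability at least $1-\delta/2$. ∎

Taking $k=1$ and $\epsilon=\mu$ gives error at most $\mathrm{opt}+2\mu$ for halfspaces. For that task, statistical query algorithms need $d^{\mathrm{poly}(1/\mu)}$ resources, by Diakonikolas, Kane, Pittas and Zarifis (2021). So the exponent of $d$ should be expected to grow polynomially in $1/\mu$.

## 6. Conclusion

Under Gaussian design, the risk of the best $k$-index predictor with a regular link can be approached within any fixed factor $1+\mu$, in time polynomial in $d$ and $1/\epsilon$. No model is needed for the response.

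Some restriction on the link appears unavoidable, since rapidly oscillating links are hard to learn under lattice assumptions; see Song, Zadik and Bruna (2021). Our exponents are large, and the procedure is not proposed for numerical use. The proof uses normality of the design in an essential way, and we do not know whether the result extends to log-concave designs.

## Appendix

### A.1. Preliminaries

We use three classical facts. The first two follow from Hermite expansions.

(F1) Let $x$ be standard normal, $\varphi$ a polynomial of degree at most $K$, and $U$ a frame. Then $\mathrm{tr}\,\Gamma(\varphi)\le K\|\varphi\|^2$ and
$$\big\|\varphi-E\{\varphi\mid(I-UU^T)x\}\big\|^2\le\mathrm{tr}\{U^T\Gamma(\varphi)U\}.$$

(F2) If $u$ and $u'$ are jointly normal and each is standard, then $|\mathrm{Cov}\{g(u),g(u')\}|\le\|Euu'^T\|_{op}\mathrm{Var}\{g(u)\}$.

(F3) (Bernstein's inequality.) If an entire function of exponential type at most $\lambda$ is bounded by one on $\mathbb R$, then its $j$th derivative is bounded by $\lambda^j$ on $\mathbb R$.

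**Lemma A.1.** *Let $g\in\mathcal G_{k,J}$ and $u\sim N(0,I_k)$, and let $u'$ be any random vector on the same probability space. Then*
$$E|g(u)-g(u')|\le4\sqrt{J\,E|u-u'|}.$$
*In particular, if $E|u-u'|\le\omega$, the risks of $g(u)$ and $g(u')$ differ by at most $4\xi$.*

**Proof.** If exactly one of $u,u'$ lies in $S=\{g>y\}$, then $\mathrm{dist}(u,\partial S)\le|u-u'|$. This event has probability at most $Jr+E|u-u'|/r$ for every $r>0$. Optimize over $r$ and integrate over $y\in[-1,1]$. For the last claim, note that $4\sqrt{J\omega}=\xi$ and that the squared loss is 4-Lipschitz on $[-1,1]$. ∎

The next lemma uses the smoothing construction of Diakonikolas, Kane and Nelson (2010). Bounds of this kind for low-dimensional sets are also given by Klivans, Stavropoulos and Vasilyan (2026).

**Lemma A.2.** *For $\zeta\in(0,1)$ there is an even $K$, with $k\le K\le Ck^2J^2\zeta^{-6}$, such that every $J$-regular set $S\subset\mathbb R^k$ admits a polynomial $Q$ of degree at most $K$ with $Q\ge1_S$ everywhere and $\|Q(u)-1_S(u)\|\le\zeta$.*

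**Proof.** Assume $S$ is not empty. Let $r=\zeta^2/(9J)$ and $\psi(u)=\{1-\mathrm{dist}(u,S)/r\}_+$. Then $\psi\ge1_S$, the function $\psi$ is $1/r$-Lipschitz, and $\|\psi-1_S\|\le\zeta/3$ by (2.1).

Convolve $\psi$ in each coordinate with the density proportional to $\{\sin(\lambda t/4)/t\}^4$, and call the result $\psi_\lambda$. This density has spectrum in $[-\lambda,\lambda]$ and variance $C/\lambda^2$. So $|\psi_\lambda-\psi|\le\zeta/6$ everywhere when $\lambda=C\sqrt k/(r\zeta)$.

For fixed $u$, the function $t\mapsto\psi_\lambda(tu)$ is bounded by one and has exponential type at most $\lambda\sqrt k|u|$. Let $P$ be the Taylor polynomial of $\psi_\lambda$ at zero of degree $K-1$. By (F3),
$$|\psi_\lambda(u)-P(u)|\le P_1(u):=(\lambda\sqrt k\,|u|)^K/K!,$$
and $P_1$ is a polynomial because $K$ is even. Put $Q=P+P_1+\zeta/6$. Then $0\le Q-\psi\le2P_1+\zeta/3$.

For $K\ge k$ we have $E|u|^{2K}\le(3K)^K$, so $\|P_1\|\le(e\lambda\sqrt{3k/K})^K$. This is at most $2^{-K}\le\zeta/6$ once $K\ge Ck\lambda^2$. ∎

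The last preliminary is the standard cube count of Vitushkin, see Yomdin and Comte (2004). It is used only in Example 3.

**Lemma A.3.** *Suppose that $\partial S$ has Lebesgue measure zero and meets every affine subspace of $\mathbb R^k$ in at most $j$ connected components. Then $S$ is $C_kj$-regular, where $C_k$ depends only on $k$.*

**Proof.** It suffices to treat $r\le1$. Choose a grid of mesh $r$ with no vertex in $\partial S$. If a closed grid cube meets $\partial S$, take a face of least dimension that meets $\partial S$. This face has positive dimension, and its relative interior contains a whole component of the section of $\partial S$ by its affine hull.

A cube of side five meets at most $C_kr^{1-k}$ such hulls, and each face belongs to at most $2^k$ grid cubes. Hence the $r$-neighborhood of $\partial S$ has volume at most $C_kjr$ in each unit cube. Sum these bounds against the normal density. ∎

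### A.2. Proof of Proposition 2.1

By (2.4), $\|\hat q\|\le2s$. So (F1) gives $\mathrm{tr}\,M\le5Ks^2$.

Put $u=U^Tx_+$ and $u^\perp=(I-UU^T)x_+$, which are independent. For $\varphi\in\mathcal P_K$, write
$$\varphi^{(0)}=E(\varphi\mid u^\perp),\qquad\varphi^{(1)}=\varphi-\varphi^{(0)}.$$
Both are polynomials in $x_+$ of degree at most $K$. Define $\tau_1=\|\hat q^{(1)}\|^2$ and $\tau_2=\sum_ia_i\|\varphi_i^{(1)}\|^2$. By (F1) and (2.6),
$$\tau_1+s^2\tau_2\le\mathrm{tr}(U^TMU).\tag{A.1}$$

Let $D_0=D-ED$ and $t=\|D_0\|$, and assume $t>0$. Put $b=t/\eta$. Let $D_1$ be $D_0$ clipped to $[-b,b]$, and let $D_2=D_0-D_1$. Both are functions of $u$ with norm at most $t$, and
$$\mathrm{Cov}(Y,D)=E(Y_0D_1)+E(Y_0D_2).$$
The function $D_2$ vanishes outside $S=\{|D_0|>b\}$, and $P(u\in S)\le\eta^2$. Consequently $|ED_1|=|ED_2|\le\eta t$.

*The clipped part.* We have $D_1=-b+\int_{-b}^b1\{D_0>y\}\,dy$, and each set in the integral is $J$-regular. By Lemma A.2 with $\zeta=\eta^2/2$, the $L_2$ distance from $D_1$ to the polynomials in $u$ of degree at most $K$ is at most $2b\zeta=\eta t$.

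Let $P_0$ be the Hermite projection of $D_1$ on degrees $1,\dots,K$. Since $\|Y_0\|\le s$,
$$|E(Y_0D_1)-E(Y_0P_0)|\le2\eta st.$$
For fixed $X'$, the polynomial $P_0$ belongs to $\mathcal P_K$, so $E(Y_0P_0)=E(qP_0)$. Also $E(\hat q^{(0)}P_0)=0$, because $P_0$ is centered and independent of $u^\perp$. Using $\|P_0\|\le t$ and (2.4), we obtain
$$|E(Y_0D_1)|\le t\,(3\eta s+\sqrt{\tau_1}).\tag{A.2}$$

*The rare part.* Apply Lemma A.2 to $\{D_0>b\}$ and to $\{D_0<-b\}$, and add the two polynomials. This gives a polynomial $Q(u)$ of degree at most $K$ with $Q\ge1_S$ and $\|Q\|\le\eta+2\zeta\le2\eta$. Define
$$h_1(u)=\sum_ia_iE\{(\varphi_i^{(1)})^2\mid u\},\qquad h_2=Q^2+h_1.$$
Expand each $\varphi_i^{(1)}$ in the Hermite basis of $u^\perp$. This shows that $h_1$ is a sum of squares of polynomials in $u$ of degree at most $K$. Hence so is $h_2$, and $Eh_2\le4\eta^2+\tau_2$.

Inequality (2.5) extends to polynomials in $x_+$ of degree at most $K$, by conditioning on $X'$. Summing it over the squares that make up $h_2$ gives
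$$E(Y_0^2h_2/h)\le5s^2(4\eta^2+\tau_2).\tag{A.3}$$

On the other hand, $h\le2\sum_ia_i\{(\varphi_i^{(0)})^2+(\varphi_i^{(1)})^2\}$. Each $\varphi_i^{(0)}$ is independent of $u$ and has norm at most one. Since $Q\ge1$ on $S$,
$$E(h\mid u)\le2+2h_1(u)\le2h_2(u)\qquad\text{for }u\in S.\tag{A.4}$$
By the Cauchy–Schwarz inequality, (A.3) and (A.4),
$$\{E(Y_0D_2)\}^2\le E(Y_0^2h_2/h)\;E(1_SD_2^2h/h_2)\le10s^2t^2(4\eta^2+\tau_2).\tag{A.5}$$

Adding (A.2) and the square root of (A.5) yields
$$|\mathrm{Cov}(Y,D)|\le t\big\{(3+2\sqrt{10})\eta s+\sqrt{\tau_1}+\sqrt{10s^2\tau_2}\big\}.$$
The last two terms sum to at most $\sqrt{11(\tau_1+s^2\tau_2)}$. The result now follows from (A.1). ∎

### A.3. Proof of Proposition 2.2

Let $X_+=(X,X')$ with an independent $X'\sim N(0,I_k)$, and let $z=O^TX$. Define
$$G=O^T\theta_+,\qquad V=\theta_+-OG,\qquad B=(I_k-G^TG)^{1/2}=(V^TV)^{1/2}.$$
The last $k$ rows of $V$ equal $\sigma I_k$, so $B\succeq\sigma I_k$. Thus $U=VB^{-1}$ is a frame orthogonal to $O$, and
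$$\theta_+^TX_+=G^Tz+BU^TX_+.$$
The proposition follows from the next two lemmas.

**Lemma A.4.** *If $\mathrm{tr}(U^T\bar MU)\le\tau$, then (a) holds.*

**Proof.** Write $\mathcal R(f)=E(Y-f)^2$ and $R^*=R(g,\theta^*)$. Define
$$f=g(G^T[z]+BU^TX_+),\qquad f_\Omega=g(G^T[z]+B\Omega^TX).$$

We first control the rounding errors. Since $\|\theta_+-\theta^*\|_F\le\sqrt{2k}\,\sigma\le\omega$, Lemma A.1 shows that passing from $\theta^*$ to $\theta_+$ changes the risk by at most $4\xi$.

Given $z$, replacing $z$ by $[z]$ shifts the argument of the regular link $g(G^Tz+B\,\cdot)$ by at most $|z-[z]|/\sigma$. By Lemma A.1, Jensen's inequality and (2.2), this changes the risk by at most $4\xi$.

Let $\tilde G$ be the net point nearest to $G$. The inequality $\|A_1^{1/2}-A_2^{1/2}\|_{op}\le\|A_1-A_2\|_{op}^{1/2}$ for positive semidefinite matrices gives $\|\theta(\tilde G,\Omega)-\theta(G,\Omega)\|_F\le\omega$. Altogether,
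$$\mathcal R(f)\le R^*+8\xi,\qquad R\{g,\theta(\tilde G,\Omega)\}\le\mathcal R(f_\Omega)+8\xi.\tag{A.6}$$

Let a subscript $c$ denote conditioning on the cell of $z$, and put
$$t^2=m^{-k}\sum_c\mathrm{Var}_c(f),\qquad\kappa=m^{-k}\sum_c\mathrm{Cov}_c(Y,f),\qquad\kappa_\Omega=m^{-k}\sum_c\mathrm{Cov}_c(Y,f_\Omega).$$
Within a cell, $f$ is a regular function of $U^TX_+$. Apply Proposition 2.1 in each cell and use the Cauchy–Schwarz inequality over cells. This gives
$$|\kappa|\le t\big\{10\eta s+4\sqrt{5Ks^2\tau}\big\}=11\eta st.\tag{A.7}$$
By (2.4) and $11\eta\le1/2$,
$$\mathcal R(f)\ge m^{-k}\sum_c\mathrm{Var}_c(Y-f)\ge s^2-\xi+t^2-22\eta st\ge st-\xi.\tag{A.8}$$

In every cell, $f$ and $f_\Omega$ have the same conditional distribution. Hence
$$\mathcal R(f_\Omega)-\mathcal R(f)=2(\kappa-\kappa_\Omega).\tag{A.9}$$
For an independent copy $\Omega'$ of $\Omega$, we have $E\|\Omega^T\Omega'\|_F^2=k^2/(d-k)\le\eta^4$. By (F2),
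$$\mathrm{Var}_c(E_\Omega f_\Omega)=E\,\mathrm{Cov}_c(f_\Omega,f_{\Omega'})\le\eta^2\mathrm{Var}_c(f).$$
Therefore $|E_\Omega\kappa_\Omega|\le\eta st$. Combining this with (A.7)–(A.9) gives
$$E_\Omega\mathcal R(f_\Omega)\le\mathcal R(f)+24\eta st\le(1+24\eta)\{\mathcal R(f)+\xi\}.$$

By Markov's inequality, with probability at least $\eta/(1+\eta)\ge\eta/2$,
$$\mathcal R(f_\Omega)\le(1+\eta)(1+24\eta)\{\mathcal R(f)+\xi\}\le(1+\mu)\{\mathcal R(f)+\xi\}.$$
On this event (A.6) gives $R\{g,\theta(\tilde G,\Omega)\}\le(1+\mu)R^*+26\xi$, and $26\xi\le\epsilon/2$. ∎

**Lemma A.5.** *If $\mathrm{tr}(U^T\bar MU)>\tau$, then (b) holds.*

**Proof.** Take $\Lambda$ as in (2.8) and put $\Delta=\theta_+\Lambda-W$, so that $\|\Delta\|_F\le1$.

Suppose first that $|\Delta b_0|\le\nu$ for some unit vector $b_0$. With probability at least $(\nu/3)^k/2$, Step 4 uses update (i) with $|b-b_0|\le\nu$. Then $|\Delta b|\le2\nu$, and
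$$\|\Delta(I_k+bb^T)\|_F^2=\|\Delta\|_F^2+3|\Delta b|^2\le1+12\nu^2.$$
Multiply $\Lambda$ on the right by the same matrix as $W$. The first inequality in (2.8) is preserved. The determinant is multiplied by
$$2\{1+1/(2k)\}^{-k/2}\ge2e^{-1/4}\ge e^{\rho^2/2}.$$

Suppose next that all singular values of $\Delta$ exceed $\nu$, and let $\Pi=OO^T$. We claim that
$$\mathrm{tr}\{\Delta^T(\bar M+\Pi/k)\Delta\}\ge\nu^2\tau/4.\tag{A.10}$$
If $\|\Pi\Delta\|_{op}\ge\nu/2$, this holds because $\tau\le1/k$. Otherwise all singular values of $(I-\Pi)\Delta$ exceed $\nu/2$. Since $(I-\Pi)W=0$, this matrix equals $UB\Lambda$. As $\bar M\Pi=0$,
$$\mathrm{tr}(\Delta^T\bar M\Delta)=\mathrm{tr}\{(B\Lambda)^TU^T\bar MU(B\Lambda)\}\ge(\nu^2/4)\,\mathrm{tr}(U^T\bar MU),$$
which proves (A.10).

By Proposition 2.1, $\bar M+\Pi/k$ has trace at most two. So the vectors drawn in update (ii) satisfy
$$E(v^T\Delta e)^2\ge\frac{\nu^2\tau}{8k}=2\rho^2.$$
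Since $|v^T\Delta e|\le1$ and the sign of $v$ is random, $v^T\Delta e\ge\rho$ with probability at least $\rho^2/2$. On that event,
$$\|\Delta-\rho\,ve^T\|_F^2\le1-2\rho^2+\rho^2=1-\rho^2.$$
Replace $\Lambda$ by $\Lambda/\sqrt{1-\rho^2}$. The first inequality in (2.8) holds for the updated $W$, and the determinant grows by a factor of at least $e^{\rho^2/2}$. Allowing for the coin, this has probability at least $\rho^2/4$.

In both cases the probability is at least $2\pi_0$. ∎

### A.4. Proof of Theorem 2

If $d<k+k^2\eta^{-4}$, the net in Step 1 has at most $(Ck/\omega)^{Cdk}$ elements, which is within the stated cost. Then (2.7) follows from Lemma A.1. Assume from now on that $d\ge k+k^2\eta^{-4}$.

Put $\ell_j=k^{-k/2}e^{j\rho^2/2}$. The matrix $W=0$ tracks $\theta^*$ at level $\ell_0$, with $\Lambda=I_k/\sqrt k$.

For any $W$, the last $k$ rows of $\theta_+\Lambda-W$ equal $\sigma\Lambda$. So (2.8) forces $|\det\Lambda|\le\sigma^{-k}$. By the choice of $T$ we have $\ell_T>\sigma^{-k}$, and therefore no matrix tracks $\theta^*$ at level $\ell_T$.

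Call a run *successful* if it adds to $\Theta$ a frame satisfying the bound in (2.7). We claim that, if the state after $j$ rounds tracks $\theta^*$ at level $\ell_j$, then the run is successful with conditional probability at least $\pi_0^{T-j}$.

The claim is vacuous for $j=T$. Assume it for $j+1$, and consider the round that follows the first $j$. Its summaries are all valid with probability at least $1/2$, and then Proposition 2.2 applies. Under (a), the success probability is at least $\eta/2\ge2\pi_0$. Under (b), it is at least $2\pi_0\cdot\pi_0^{T-j-1}$. This proves the claim for $j$.

Each run is thus successful with probability at least $\pi_0^T$. The probability that all runs fail is at most $\delta/2$.

It remains to count the cost. The quantities $K$, $1/\rho$ and $\log(1/\pi_0)$ are at most $(2kJ/\mu)^C$. The quantities $m$, $1/\omega$ and $1/\sigma$ are at most $(CkJ/\epsilon)^C$. Hence
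$$T\log(1/\pi_0)\le(2kJ/\mu)^C\log(2/\epsilon).$$
One round costs a polynomial in $N\le(d+1)^K$, $m^k$, $1/\eta$ and the size $(Ck/\omega)^{Ck^2}$ of the net in Step 3. Multiplying by $T$ and by the number of runs gives the bound $\mathcal T$. ∎
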